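\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.06in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[sc]{mathpazo}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{leftmargin=2.6em,itemsep=.25ex,topsep=.55ex}
\setlist[itemize]{leftmargin=1.85em,itemsep=.25ex,topsep=.55ex}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{claimproof}[1][\proofname]{\proof[#1]}{\endproof}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Pow}{\mathcal{P}}
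\newcommand{\Meas}{\mathcal{M}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Node}{\mathsf{Node}}
\newcommand{\Eq}{\mathsf{Eq}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{tp}

\title{The maximal length of an automorphism tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an infinite cardinal $\kappa$, let $\theta_\kappa$ be the least ordinal outside the $E$-closure of $\Pow(\kappa)$. We prove in ZFC that $\theta_\kappa$ is the largest length of the automorphism tower of a centerless group of cardinality $\kappa$, and that every smaller successor ordinal is such a length too. In particular, some countable centerless group has a tower longer than all the projective ordinals.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

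If $G$ has trivial center then so does $\aut(G)$, and conjugation realizes $G$ as a normal subgroup of $\aut(G)$. Iterating, with unions at limit stages, produces the automorphism tower $(G_\alpha)_{\alpha\in\mathrm{Ord}}$, where $G_0=G$ and $G_{\alpha+1}=\aut(G_\alpha)$. Its length $\tau(G)$ is the first $\alpha$ with $G_{\alpha+1}=G_\alpha$. Wielandt \cite{Wielandt} proved that $\tau(G)$ is finite for finite $G$, and Thomas \cite{Thomas,thomasII} proved that $\tau(G)<(2^{|G|})^+$ for infinite $G$. The book \cite{ThomasBook} surveys the subject.

Let $\tau_\kappa$ be the least ordinal exceeding $\tau(G)$ for all centerless $G$ of infinite cardinality $\kappa$. Thomas' results give $\kappa^+\leq\tau_\kappa<(2^\kappa)^+$, which leaves the problem of determining $\tau_\kappa$. Just, Shelah and Thomas \cite{JuShTh} showed by forcing that for uncountable $\kappa$ it is consistent that $\tau_\kappa$ is very large, and Shelah \cite{Sh:810} proved $\tau_\kappa>2^\kappa$ for singular strong limit $\kappa$ of uncountable cofinality. Recently Halevi and Kaplan \cite{HK} found, for every $\kappa$, a group of cardinality $\kappa$ with $\tau(G)=\kappa^+$. They left open whether $\kappa^+$ can always be exceeded. From above, Kaplan and Shelah \cite{KS} bounded the towers of countable groups by the inductive ordinal of second order arithmetic, and L\"ucke \cite{Luecke} bounded $\tau_\kappa$ in terms of admissible sets containing $\Pow(\kappa)$.

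We determine $\tau_\kappa$ for every $\kappa$. Let $E(\Pow(\kappa))$ be the least transitive set that has $\Pow(\kappa)$ as an element and is closed under Normann's $E$-recursive functions, which are recalled below. Let $\theta_\kappa=E(\Pow(\kappa))\cap\mathrm{Ord}$.

\begin{theorem*}[Theorem \ref{T:main}]
For every infinite cardinal $\kappa$,
\[\max\{\tau(G): G\text{ is centerless and }|G|=\kappa\}=\theta_\kappa,\]
so $\tau_\kappa=\theta_\kappa+1$. Moreover, each successor ordinal below $\theta_\kappa$ equals $\tau(G)$ for some such $G$.
\end{theorem*}

The ordinal $\theta_\kappa$ is closed under ordinal arithmetic and exceeds the rank of every well-founded relation definable over $H(\kappa^+)$ (Remark \ref{R:size}). So it is much larger than $\kappa^+$, and $\theta_\omega>\boldsymbol{\delta}^1_n$ for all $n$. In Harrington's models with a large continuum and a projective well-ordering of the reals \cite{Harrington}, we get a countable $G$ with $\tau(G)>2^{\aleph_0}>\aleph_1$. On the other hand $E(\Pow(\omega))$ is not admissible \cite{Sacks}, so $\theta_\omega$ is smaller than the height of any admissible set containing $\Pow(\omega)$. We do not know whether every limit ordinal between $\kappa^+$ and $\theta_\kappa$ is the length of a tower.

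As in \cite{HK}, whose example goes back to Hartley \cite{hartley}, we compute a normalizer tower in a semidirect product of a module and a group acting on it. In \cite{HK} the acting group has cardinality $\kappa$ and lies in the first term of the tower, which forces termination by stage $\kappa^+$. Here it is a group of measures of cardinality $2^\kappa$ that enters the tower gradually, and this lets the tower carry out computations. The idea of building towers from well-founded orders approximated by inverse systems appears in \cite{Sh:810}.

\subsection*{$E$-recursion.}
The partial $E$-recursive functions $\{e\}$, $e<\omega$, take arbitrary sets as arguments. They are generated inductively by the following schemes, where $e$ codes the number of the scheme and its numerical data, and $\bar x=(x_1,\dots,x_n)$.
\begin{enumerate}[label=(E\arabic*)]
\item $\{e\}(\bar x)=x_i$.
\item $\{e\}(\bar x)=x_i\setminus x_j$.
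\item $\{e\}(\bar x)=\{x_i,x_j\}$.
\item $\{e\}(\bar x)\simeq\bigcup_{y\in x_1}\{c\}(y,x_2,\dots,x_n)$.
\item $\{e\}(\bar x)\simeq\{c\}(\{d_1\}(\bar x),\dots,\{d_m\}(\bar x))$.
\item $\{e\}(\bar x)\simeq\{x_1\}(x_2,\dots,x_m)$, where $m\leq n$ and $x_1\in\omega$.
\end{enumerate}
In (E4)--(E6) the left side converges when all the computations on the right side do.

\begin{fact}[\cite{Normann}, {\cite[Chapter X]{Sacks}}]\label{F:E}
The partial $E$-recursive functions include the rudimentary functions, and hence $\Delta_0$-separation. They are closed under definition by cases, transfinite recursion and the formation of images $\{f(y,\bar z):y\in x\}$, and they satisfy the recursion theorem.
\end{fact}

\begin{remark}\label{R:size}
The set of well-founded relations on $\kappa$ is computable from $\Pow(\kappa)$. By the recursion theorem, the collapse and the rank of a well-founded relation are computable from the relation. Thus $E(\Pow(\kappa))$ contains $H(\kappa^+)$, every well-founded relation definable over $H(\kappa^+)$ with parameters, and the rank of every such relation.
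\end{remark}

\subsection*{AI Statement.} The proofs and the text of this paper were produced by an AI model, with \cite{HK} as the starting point.

\section{The Main Construction}

Throughout, $\kappa$ is an infinite cardinal and $I=\Pow(\kappa)$. Note that $I$ is a transitive set. We give it the compact topology of the product $2^\kappa$. The normalizer tower of $H_0\leq\Gamma$ is given by $H_{\alpha+1}=N_\Gamma(H_\alpha)$, with unions at limits, and its length is the first $\alpha$ with $H_{\alpha+1}=H_\alpha$.

We first translate certain normalizer towers into a combinatorial process on simplicial complexes. We then prove the upper bound, and finally show that the process can run for $\theta_\kappa$ steps.

\subsection*{From complexes to towers.}
Following \cite{Sh:810}, call a topological group a \emph{$\kappa$-automorphism group} if it is isomorphic to a closed subgroup of $\Sym(\kappa)$ with the pointwise topology.

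\begin{fact}[{\cite[Lemma 1.8]{JuShTh}}, in the form of {\cite[Fact 2.1]{HK}}]\label{F:JST}
If a subgroup of cardinality at most $\kappa$ of a $\kappa$-automorphism group has a normalizer tower of length $\alpha$, then $\tau(G)=\alpha$ for some centerless $G$ of cardinality $\kappa$.
\end{fact}

\begin{fact}\label{F:closure}
The class of $\kappa$-automorphism groups contains the discrete groups of cardinality at most $\kappa$. It is closed under closed subgroups, products of at most $\kappa$ factors, and semidirect products with respect to jointly continuous actions.
\end{fact}
\begin{proof}
The class consists of the non-archimedean Ra\u{\i}kov complete groups of weight at most $\kappa$ (see the proof of \cite[Fact 2.2]{HK} for references), so only $A\rtimes B$ needs comment. Given an open subgroup $A'\leq A$, there are open subgroups $A''\leq A$ and $B'\leq B$, with $B'$ as small as we wish, such that $B'\cdot A''\subseteq A'$. The open subgroups $\langle B'\cdot A''\rangle\rtimes B'$ form a basis at the identity. If $(a_ib_i)$ is a two-sided Cauchy net then so is its projection $(b_i)$, and hence so is $(a_i)$, being a product of two such nets. Thus $(a_ib_i)$ converges.
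\end{proof}

A permutation module lets us start from any closed subgroup. Similar devices are used in \cite{JuShTh,Sh:810}.

\begin{lemma}\label{L:closed start}
If a closed subgroup $H_0$ of a $\kappa$-automorphism group $\Gamma$ has a normalizer tower of length $\alpha$, then $\tau(G)=1+\alpha$ for some centerless $G$ of cardinality $\kappa$.
\end{lemma}
\begin{proof}
Assume $\Gamma$ is closed in $\Sym(\kappa)$ and let $(O_j)_{j\in J}$ list the orbits of $H_0$ on $\kappa^{<\omega}$. Let $W$ be the discrete $\FF_2$-vector space with basis $J\times\kappa^{<\omega}$, with $\Gamma$ acting on the second coordinate. Let $W_0\subsetneq W$ be spanned by the pairs $(j,x)$ with $x\in O_j$. As $H_0$ is closed, it consists of exactly the permutations preserving every $O_j$. So the normalizer of $W_0$ in $W\rtimes\Gamma$ is $W\rtimes H_0$, and term $1+\beta$ of the tower of $W_0$ is $W\rtimes H_\beta$. Apply Fact \ref{F:JST}.
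\end{proof}

\begin{lemma}\label{L:one step}
Let $R$ be a commutative ring, $M$ an $R$-module, $B$ an abelian group, and $u:B\to R^\times$ and $c:B\to M$ homomorphisms. Let $\Gamma=(R\oplus M)\rtimes B$, where
\[b\cdot(r,m)=\bigl(u(b)r,\ u(b)(m+rc(b))\bigr).\]
If $M'\leq M$ is a submodule and $B'\leq c^{-1}(M')$, then
\[N_\Gamma\bigl((R\oplus M')\rtimes B'\bigr)=(R\oplus M'')\rtimes c^{-1}(M'),\]
where $M''=\{m\in M:\forall b\in B',\ (u(b)-1)m\in M'\}$ is a submodule containing $M'$.
\end{lemma}
\begin{proof}
Write $H=(R\oplus M')\rtimes B'$, and let $a=(r,m)\in R\oplus M$ and $b\in B$. If $ab$ normalizes $H$ then $b$ preserves $H\cap(R\oplus M)=R\oplus M'$, and applying $b$ to $(1,0)$ gives $c(b)\in M'$. Conversely, if $c(b)\in M'$ then $b$ normalizes $H$, since $B$ is abelian. Finally, $a$ normalizes $H$ if and only if $b'\cdot a-a\in R\oplus M'$ for all $b'\in B'$. The second coordinate of $b'\cdot a-a$ is congruent to $(u(b')-1)m$ modulo $M'$.
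\end{proof}

Fix a countable subfield $k\subseteq\mathbb R$ closed under $\exp$, with the discrete topology.\footnote{Any countable field would do, except in Proposition \ref{P:successor}.} For a compact zero-dimensional space $X$ of weight at most $\kappa$, let $\Meas(X)$ be the vector space of finitely additive $k$-valued measures on its clopen sets. This is a closed subgroup of a product of at most $\kappa$ copies of $k$. The support of $\mu$ is the closed set of points all of whose neighborhoods contain a clopen set of nonzero measure. By compactness, $\supp\mu$ misses an open set $U$ exactly when $\mu$ vanishes on all clopen subsets of $U$, which is a closed condition on $\mu$. The product measure $\mu\otimes\nu$ is bilinear and continuous in $(\mu,\nu)$, and $\supp(\mu\otimes\nu)=\supp\mu\times\supp\nu$.

A \emph{vertex space} is a topological sum $T=V\sqcup\bigsqcup_{n<\omega}T_n$, where $V$ is discrete of cardinality at most $\kappa$ and each $T_n$ is compact and zero-dimensional of weight at most $\kappa$. Put $L=V\sqcup\omega$ and $T_v=\{v\}$ for $v\in V$. The sets $T_\ell$, $\ell\in L$, are the \emph{levels}. A \emph{packet} is the support of a nonzero measure on one level. In particular, singletons are packets. A \emph{configuration} is a finite subset of $T$ with at most one vertex on each level. The configurations form the space
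\[\Conf(T)=\bigsqcup_{\sigma\in[L]^{<\omega}}T_\sigma,\qquad T_\sigma=\prod_{\ell\in\sigma}T_\ell.\]
We write $F\sqcup F'$ for the union of two configurations, and regard it as defined only if they use disjoint sets of levels. Vertices are identified with singletons.

A \emph{complex} is a possibly empty set $K\subseteq\Conf(T)$ closed under subsets, and its elements are its \emph{faces}. For $Y\subseteq\Conf(T)$ we have the subcomplex
\[K/Y=\{F:F\sqcup F'\in K\text{ for some }F'\in Y\},\]
and we write $K/F$ for $K/\{F\}$. If $K$ and $K'$ use disjoint sets of levels, their join is $K*K'=\{F\sqcup F':F\in K,\ F'\in K'\}$. If $A$ is a set of vertices on distinct levels, $\langle A\rangle$ is the complex of its finite subsets.

\begin{definition}\label{D:rule}
A \emph{rule} on $T$ assigns a complex $K_t$ to each $t\in T$. It is \emph{open} (\emph{closed}) if $D=\{(t,F):F\in K_t\}$ is open (closed) in $T\times\Conf(T)$. For $Y\subseteq T$ put $K_Y=\bigcup_{t\in Y}K_t$. Given a rule, we define when an arbitrary complex $K$ is \emph{alive} (otherwise \emph{dead}) and when a packet $Y$ is \emph{active}.
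\begin{itemize}
\item At $0$: $K$ is alive if $K\neq\emptyset$, and $Y$ is active if $K_Y=\emptyset$.
\item At $\alpha+1$: $K$ is alive if $K/Y'$ is alive at $\alpha$ for some packet $Y'$ active at $\alpha$, and $Y$ is active if $K_Y$ is dead at $\alpha$.
\item At a limit: $K$ is alive if it is alive at all earlier stages, and $Y$ is active if it is active at some earlier stage.
\end{itemize}
Let $\rho(K)$ be the supremum of the stages at which $K$ is alive. It may be $\infty$, and we set $\rho(\emptyset)=-1$. A \emph{clique} of $K$ is an infinite set of eventually active vertices all of whose finite subsets are in $K$.
\end{definition}

\begin{lemma}\label{L:basic}
Fix a rule.
\begin{enumerate}
\item $K$ is alive at $\alpha$ if and only if $\alpha\leq\rho(K)$. Also $\rho(K\cup K')=\max\{\rho(K),\rho(K')\}$.
\item A packet $Y$ is always active if $K_Y=\emptyset$, and otherwise is active exactly at the stages $\geq\rho(K_Y)+2$. If $Y$ is active at $\alpha$ then so are its points.
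\item Suppose that $K'$ contains every face of $K$ whose vertices all become active before $\alpha$. If $K$ is alive at $\alpha$ then so is $K'$.
\item Suppose that $K$ is alive at $\alpha$, and that $A$ is a set of vertices active at $\alpha$, on distinct levels not used by $K$. If $|A|=n<\omega$ then $\rho(K*\langle A\rangle)\geq\alpha+n$. If $A$ is infinite then $\rho(K*\langle A\rangle)=\infty$.
\item If $K$ is closed in $\Conf(T)$ and $\rho(K)=\infty$, then $K$ has a clique.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By induction, being alive at $\alpha$ passes to larger complexes. As $K/Y\subseteq K$, the stages at which $K$ is alive form an initial segment, which is closed by definition. The second assertion follows by induction from $(K\cup K')/Y=K/Y\cup K'/Y$. Item (2) follows from (1).

(3) We show by induction on $\beta\leq\alpha$, for all such pairs at once, that if $K$ is alive at $\beta$ then so is $K'$. For $\beta=0$ use the empty face. At successors, note that if $Y$ is active before $\alpha$ then by (2) the pair $(K/Y,K'/Y)$ again satisfies the hypothesis.

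(4) Use $(K*\langle A\rangle)/a=K*\langle A\setminus\{a\}\rangle$ for $a\in A$. In the first case induct on $n$. In the second induct on the stage, for all infinite $A$ at once.

(5) The packets form a set, so we can successively choose eventually active packets $Y_1,Y_2,\dots$ with $\rho(K/Y_1/\cdots/Y_n)=\infty$. They lie on distinct levels. The sets $\{(y_i)\in\prod_iY_i:\{y_1,\dots,y_n\}\in K\}$ are compact, nonempty and decreasing. A point of their intersection gives a clique.
\end{proof}

For $Z\subseteq T\times\Conf(T)$ and a packet $Y$, put
\[K_Z=\bigcup_{(t,F)\in Z}K_t/F,\qquad Z\cdot Y=\{(t,F\sqcup y):(t,F)\in Z,\ y\in Y\}.\]
Then $K_{Z\cdot Y}=K_Z/Y$, and $K_Z=\emptyset$ if and only if $Z\cap D=\emptyset$.

Call a rule \emph{realizable} if it is open and there are distinct $v_0,v_1,\ldots\in V$ such that $K_{v_n}=\emptyset$ and $\{v_0,\dots,v_n\}\in K_t$ for all $n<\omega$ and $t\in T_n$. For such a rule let
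\[R=\prod_{\sigma\in[L]^{<\omega}}\Meas(T_\sigma),\qquad M=\prod_{\ell\in L,\ \sigma\in[L]^{<\omega}}\Meas(T_\ell\times T_\sigma),\qquad B=\bigoplus_{v\in V}\Meas(T_v)\times\prod_{n<\omega}\Meas(T_n),\]
where the direct sum is discrete and $\Meas(T_\emptyset)=k$. The formula $(rr')_\sigma=\sum_{\sigma=\sigma'\sqcup\sigma''}r_{\sigma'}\otimes r'_{\sigma''}$ makes $R$ a commutative topological ring. The same formula, with $\ell$ held fixed, makes $M$ a topological $R$-module. Taking the union of the supports of the components, we get $\supp r\subseteq\Conf(T)$ for $r\in R$ and $\supp m\subseteq T\times\Conf(T)$ for $m\in M$. For $b=(b_\ell)_{\ell\in L}\in B$ set
\[u(b)_\sigma=\bigotimes_{\ell\in\sigma}b_\ell,\qquad c(b)_{\ell,\emptyset}=b_\ell,\qquad c(b)_{\ell,\sigma}=0\ \text{ for }\sigma\neq\emptyset.\]
Thus $u(b)=\prod_\ell(1+b_\ell)$. Two measures on the same level have product $0$ in $R$, so $u$ is a homomorphism, as is $c$. Both are continuous. Hence the group $\Gamma=(R\oplus M)\rtimes B$ of Lemma \ref{L:one step} is a $\kappa$-automorphism group.

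Let $M_0=\{m:\supp m\cap D=\emptyset\}$. It is a submodule because each $K_t$ is closed under subsets, and it is closed because $D$ is open. With $B_0=c^{-1}(M_0)$, we get a closed subgroup $\Gamma_0=(R\oplus M_0)\rtimes B_0$.

\begin{proposition}\label{P:realization}
For a realizable rule, the normalizer tower of $\Gamma_0$ in $\Gamma$ is $\Gamma_\alpha=(R\oplus M_\alpha)\rtimes B_\alpha$, where
\begin{enumerate}
\item $m\in M_\alpha$ if and only if $K_{\supp m}$ is dead at $\alpha$;
\item $b\in B_\alpha$ if and only if $b$ has finitely many nonzero components and their supports are active at $\alpha$.
\end{enumerate}
If $\alpha\leq\rho(K_t)<\infty$ for some $t$, then $M_{\alpha+1}\neq M_\alpha$.
\end{proposition}
\begin{proof}
By Lemma \ref{L:one step} the tower has this form, with $B_{\alpha+1}=c^{-1}(M_\alpha)$ and
\[M_{\alpha+1}=\{m:\forall b\in B_\alpha,\ (u(b)-1)m\in M_\alpha\}.\]
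We prove (1) and (2) together by induction. They hold at $0$, since $K_t=\emptyset$ only for $t\in V$. Limit stages are immediate. Assume that they hold at $\alpha$.

The group $B_\alpha$ is generated by the measures $\nu$ on single levels whose supports are active at $\alpha$, and $u(\nu)-1=\nu$. So $m\in M_{\alpha+1}$ if and only if $\nu m\in M_\alpha$ for all these $\nu$. Since $\supp(\nu m)=\supp m\cdot\supp\nu$, we have $K_{\supp(\nu m)}=K_{\supp m}/\supp\nu$. This gives (1) at $\alpha+1$.

Next, $b\in B_{\alpha+1}$ if and only if $K_{\supp c(b)}=\bigcup_\ell K_{\supp b_\ell}$ is dead at $\alpha$. If infinitely many $b_\ell$ are nonzero, this complex contains $\langle\{v_n:n<\omega\}\rangle$, so it never dies, by Lemma \ref{L:basic}(4). Otherwise it is dead exactly when each $K_{\supp b_\ell}$ is. This gives (2).

Finally, suppose $M_{\alpha+1}=M_\alpha$. As the $B_\beta$ increase, $M_\beta=M_\alpha$ for all $\beta\geq\alpha$. Applying (1) to the point mass at $(t,\emptyset)$ rules out $\alpha\leq\rho(K_t)<\infty$.
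\end{proof}

\subsection*{Closed rules.}
The rule we want will compare elements of $I$ for equality, so it will be closed rather than open. To realize it, we spend an initial segment of the tower checking $\kappa$ clopen conditions one after another.

For a face $F$ of a complex with vertices in $V$, define its rank recursively as $\rk(F)=\sup(\rk(F\sqcup v)+1)$, where $F\sqcup v$ ranges over faces. For each $\gamma<\kappa^+$ there is a complex $\Delta_\gamma$ on at most $\kappa$ vertices with $\rk(\emptyset)=\gamma$. Indeed, start with $\{\emptyset\}$, join with $\langle v\rangle$ for a new $v$ at successors, and take a union of copies on disjoint vertex sets at limits. If the vertices of a copy of $\Delta_\gamma$ lie in $V$ and are active at $0$, then $\rho(\Delta_\gamma/F)=\rk(F)$ by induction, so $\rho(\Delta_\gamma)=\gamma$.

Let $\Lambda=\kappa\cdot\omega$ and $\delta=\Lambda\cdot\kappa<\kappa^+$ (ordinal products). As $\Lambda$ is a power of $\omega$, it is closed under the natural sum $\oplus$.

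\begin{lemma}\label{L:test}
Fix a rule. Let $\Theta$ be a copy of $\Delta_{\kappa+2}$ and let $\Theta_i$, $i<\kappa$, be copies of $\Delta_\Lambda$, all on disjoint subsets of $V$. Suppose that the vertices of $\Theta$ are active at $0$ and that those of $\Theta_i$ first become active at $\Lambda i+2$. Let $\Xi$ be the complex of finite sets $E=E_*\cup\bigcup_iE_i$ with $E_*\in\Theta$ and $E_i\in\Theta_i$, and let $\Xi_i=\{E\in\Xi:E_i=\emptyset\}$. Then
\begin{enumerate}
\item $\Xi$ is alive at $\delta+2$, while $\Xi/v$ is dead at $\delta+2$ for every $v\in V$;
\item each $\Xi_i$ is dead at $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $E\in\Xi$ \emph{survives to} $\alpha$ if $\Xi/E$ is alive at $\alpha$. Thus $E$ survives to $\alpha+1$ if and only if some face $E\sqcup v$, with $v$ active at $\alpha$, survives to $\alpha$. The ranks of $E_*$ and $E_i$ are computed in $\Theta$ and $\Theta_i$. We prove by induction on $i\leq\kappa$ that for $n=0,1,2$,
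\begin{equation}\label{E:survive}
E\text{ survives to }\Lambda i+n\iff E_j=\emptyset\text{ for all }j<i,\text{ and }\rk(E_*)\geq2\cdot i+n.
\end{equation}
The vertices of $\Xi$ active at $\Lambda i$ or at $\Lambda i+1$ are those of $\Theta$ and of the $\Theta_j$ with $j<i$. So the case $n=0$ implies the other two. The case $n=0$ is clear for $i=0$ and for limit $i$.

To pass from $i$ to $i+1$, we use two statements, each proved by induction on $\beta\leq\Lambda$.
\begin{enumerate}[label=(\alph*)]
\item If $E$ survives to $\Lambda i+\beta$ then $\rk(E_*)\oplus\rk(E_i)\geq\beta$. Indeed, by \eqref{E:survive} the vertex added at a successor step must belong to $\Theta$ or to $\Theta_i$, and adding it lowers this sum.
\item If $E$ survives to $\Lambda i+2$ and $\rk(E_i)\geq\beta$, then $E$ survives to $\Lambda i+2+\beta$. Indeed, the vertices of $\Theta_i$ are now active, and adding one does not affect the right side of \eqref{E:survive}.
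\end{enumerate}
We have $\rk(E_*)<\Lambda$, and $\rk(E_i)=\Lambda$ exactly when $E_i=\emptyset$. Hence $E$ survives to $\Lambda(i+1)$ if and only if it survives to $\Lambda i+2$ and $E_i=\emptyset$. This completes the induction.

For $i=\kappa$ and $n=2$, \eqref{E:survive} says that $\emptyset$ is the only face surviving to $\delta+2$, which is (1). For (2), if $\Xi_i/E$ is alive at $\Lambda i$ then so is $\Xi/E$. So the proof of (a) shows that if $\Xi_i/E$ is alive at $\Lambda i+\beta$, with $\beta\leq\Lambda$, then $\rk(E_*)\geq\beta$. Thus $\Xi_i$ is dead at $\Lambda(i+1)$.
\end{proof}

\begin{proposition}\label{P:closed to open}
Let $(K_t)$ be a closed rule on $T=\bigsqcup_{n<\omega}T_n$. There is a realizable rule $(\widetilde K_t)$ on a vertex space $V\sqcup T$, with associated function $\widetilde\rho$, such that $\widetilde\rho(\widetilde K_t)=\delta+2+\rho(K_t)$ for all $t\in T$ with $K_t\neq\emptyset$.
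\end{proposition}
\begin{proof}
Let $V$ consist of vertices $v_n$ for $n<\omega$, the vertices of one copy of $\Delta_\gamma$ for each $\gamma\leq\delta$, and the vertices of complexes $\Theta$ and $\Theta_i$ as in Lemma \ref{L:test}, all disjoint. Set $\widetilde K_v=\Delta_{\Lambda i}$ if $v$ is a vertex of $\Theta_i$, and $\widetilde K_v=\emptyset$ for all other $v\in V$. By Lemma \ref{L:basic}(2), the hypotheses of Lemma \ref{L:test} hold however we define the rule on $T$.

Let $(C_i)_{i<\kappa}$ list, with repetitions allowed, the compact open subsets of $T\times\Conf(T)$ disjoint from $D=\{(t,F):F\in K_t\}$. Since $D$ is closed, every compact set disjoint from $D$ lies in some $C_i$. For $t\in T_n$, let $K^*_t$ consist of the sets $E\cup F$, with $E\in\Xi$ and $F\in\Conf(T)$, such that
\[(t,F')\notin C_i\quad\text{whenever }E_i\neq\emptyset\text{ and }F'\subseteq F.\]
Put $\widetilde K_t=\langle\{v_0,\dots,v_n\}\rangle\cup\Delta_\delta\cup K^*_t$. For fixed $E$ the displayed condition is clopen, so the new rule is realizable. Because of $\Delta_\delta$, no vertex of $T$ becomes active in it before $\delta'=\delta+2$.

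For compact $Z\subseteq T\times\Conf(T)$, let $K^*_Z=\bigcup_{(t,F)\in Z}K^*_t/F$, and consider the faces of $K^*_Z$ contained in $V$. If $Z$ meets $D$, they form exactly $\Xi$. If not, then $Z\subseteq C_i$ for some $i$, and they all lie in $\Xi_i$. By Lemmas \ref{L:basic}(3) and \ref{L:test}, in the new rule:
\begin{enumerate}[label=(\roman*)]
\item if $K_Z\neq\emptyset$ then $K^*_Z$ is alive at $\delta'$, and otherwise it is dead at $\delta$;
\item $K^*_Z/v$ is dead at $\delta'$ for every $v\in V$.
\end{enumerate}

\begin{claim}
For compact $Z$, $K^*_Z$ is alive at $\delta'+\alpha$ in the new rule if and only if $K_Z$ is alive at $\alpha$ in the old rule. A packet $Y\subseteq T$ is active at $\delta'+\alpha$ in the new rule if and only if it is active at $\alpha$ in the old rule.
\end{claim}
\begin{claimproof}
From stage $\delta+1$ on, $\widetilde K_Y$ is alive exactly when $K^*_{Y\times\{\emptyset\}}$ is. So (i) gives both assertions for $\alpha=0$, and the first assertion at $\alpha$ gives the second at $\alpha+1$. By (ii), only packets $Y\subseteq T$ can witness that $K^*_Z$ is alive at $\delta'+\alpha+1$. For these, $Z\cdot Y$ is compact, $K^*_Z/Y=K^*_{Z\cdot Y}$ and $K_Z/Y=K_{Z\cdot Y}$. So the two assertions at $\alpha$ give the first at $\alpha+1$. Limits are immediate.
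\end{claimproof}
The proposition is the case $Z=\{(t,\emptyset)\}$.
\end{proof}

\subsection*{The upper bound.}
Before writing down a rule, we show that no tower is longer than $\theta_\kappa$. We use the coding by types from \cite{KS}. The additional point is that the stage at which an element appears can be computed without searching through the ordinals.

\begin{proposition}\label{P:upper}
If $G$ is centerless and $|G|=\kappa$, then $\tau(G)\leq\theta_\kappa$.
\end{proposition}
\begin{proof}
Let $G_\infty=G_{\tau(G)}$. For $g\in G_\infty$ let $\tp(g)=\{w\in G*\langle X\rangle:w(g)=1\}$, where $G*\langle X\rangle$ is the free product of $G$ with an infinite cyclic group. By \cite[Section 3]{KS}, the map $\tp$ is injective and $N_{G_\infty}(G_\alpha)=G_{\alpha+1}$ for all $\alpha$. Take $G$ to have universe $\kappa$, fix a bijection of $G*\langle X\rangle$ with $\kappa$, and identify $g$ with $\tp(g)\in I$. Below, ``computable'' means $E$-recursive in $I$ and these data, all of which belong to $E(I)$. We use Fact \ref{F:E} freely.

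First, the map $\alpha\mapsto(G_\alpha,\cdot)$ is computable by transfinite recursion. Only the successor step needs an argument. Maps $G\to I$ are coded by elements of $I$, so from $G_\alpha$ we can compute the set of homomorphisms $f:G\to G_\alpha$. Let $w^f$ result from applying $f$ to the coefficients of $w$, and put
\[\varphi_f=\{(h,h')\in G_\alpha^2:\forall w,\ w(h)=1\leftrightarrow w^f(h')=1\}.\]
If $\varphi\in\aut(G_\alpha)$ and $f=\varphi\restriction G$, then $\varphi_f=\varphi$, because $\tp$ is injective. So $\aut(G_\alpha)$ is the set of those $\varphi_f$ that are automorphisms. From it we compute the types of its elements and their multiplication.

Let $o(g)$ be the least $\alpha$ with $g\in G_\alpha$. By the recursion theorem there is a partial computable function $\Phi$ that acts as follows on (the type of) $g\in G_\infty$. If $g\in G$, it returns $0$. Otherwise it sets
\[\alpha_0=0,\qquad\alpha_{n+1}=\sup\bigl(\{\alpha_n\}\cup\{\Phi(g^{\epsilon}hg^{-\epsilon}):h\in G_{\alpha_n},\ \epsilon=\pm1\}\bigr),\]
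and returns $(\sup_n\alpha_n)+1$. The types of the conjugates are found as follows. For $n=0$ we have $h\in G$, and $w\in\tp(g^\epsilon hg^{-\epsilon})$ if and only if $w(X^\epsilon hX^{-\epsilon})\in\tp(g)$. For $n\geq1$ we use the map $f(a)=g^{-\epsilon}ag^\epsilon$ on $G$, which was computed at the step $n=0$. Then $w\in\tp(g^\epsilon hg^{-\epsilon})$ if and only if $w^f(h)=1$, and this can be evaluated in $G_{\alpha_n}$ provided that $f(G)\subseteq G_{\alpha_1}$.

We show by induction on $o(g)$ that $\Phi(g)$ converges to $o(g)$. Let $o(g)=\alpha+1$, so $g$ normalizes $G_\alpha$. If $\alpha_n\leq\alpha$, then all the conjugates considered at step $n$ lie in $G_\alpha$, where $\Phi$ agrees with $o$. They therefore lie in $G_{\alpha_{n+1}}$, and $\alpha_{n+1}\leq\alpha$. For $n=0$ this also verifies the proviso. So all the $\alpha_n$ are defined, and $\beta=\sup_n\alpha_n\leq\alpha$. Since $g$ normalizes $G_\beta=\bigcup_nG_{\alpha_n}$, we have $g\in G_{\beta+1}$, and hence $\beta=\alpha$.

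Thus $o(g)\in E(I)$ for every $g\in G_\infty$, which gives $G_\infty=G_{\theta_\kappa}$.
\end{proof}

\subsection*{The example.}
It is convenient to replace $E$-recursion by a model of computation with a single instruction.

\begin{definition}\label{D:program}
A \emph{program} is a countable set of predicate symbols, in which each $n$-ary symbol $\mathsf P$ is assigned a closed set $Z_{\mathsf P}\subseteq I^{n+1}$ and two $(n+1)$-ary symbols $\mathsf P^0,\mathsf P^1$. A \emph{call} is an expression $p=\mathsf P(\bar a)$ with $\bar a\in I^n$. Put $Y(p)=\{y:(\bar a,y)\in Z_{\mathsf P}\}$, and $p_{y,\epsilon}=\mathsf P^\epsilon(\bar a,y)$ for $\epsilon=0,1$.

Convergence and truth are defined inductively. The call $p$ \emph{converges} if for every $y\in Y(p)$, the call $p_{y,0}$ converges and, in case it is true, $p_{y,1}$ converges too. The calls required to converge here are the \emph{subcalls} of $p$. A convergent $p$ is \emph{false} if $p_{y,0}$ and $p_{y,1}$ are both true for some $y\in Y(p)$, and is \emph{true} otherwise. Its \emph{height} is $|p|=\sup\{|q|+1:q\text{ is a subcall of }p\}$.
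\end{definition}

The next lemma is a variant of Normann's simulation of $E$-recursion by recursion in higher types \cite{Normann}. We give a proof because we need the atomic conditions to be closed.

\begin{lemma}\label{L:program}
There is a program that has, for every $\alpha<\theta_\kappa$, a true call of height at least $\alpha$.
\end{lemma}
\begin{proof}
We shall define predicates by formulas built from predicate symbols and closed conditions using $\neg$, $\wedge$ and $\exists y\in I$. In $\varphi\wedge\psi$, the formula $\psi$ is consulted only if $\varphi$ is true. In $\exists y\,\varphi$, the formula $\varphi$ is consulted for all $y$. The connectives $\vee$, $\to$ and $\forall$ are the usual abbreviations.

A countable system of such definitions, possibly circular, yields a program. Give a symbol to each formula together with each finite list of variables containing its free variables. The constant $\top$ is obtained from $Z_{\mathsf P}=\emptyset$. The negation of a closed condition $A$ is obtained from $Z_{\mathsf P}=A\times I$ and $(\mathsf P^0,\mathsf P^1)=(\top,\top)$. With $Z_{\mathsf P}=I^{n+1}$, the pair $(\varphi,\top)$ gives $\neg\exists y\,\varphi$, and the pair $(\varphi,\psi)$, with $y$ a dummy variable, gives $\neg(\varphi\wedge\psi)$. In particular we have negation, as $\neg(\varphi\wedge\top)$, and so we have all the operations. A predicate defined by $\varphi$ is implemented as $\neg\neg\varphi$. A convergent formula has greater height than each formula it consults.

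On $I$, inclusion and equality are closed conditions, and membership is expressed by a formula that always converges. Indeed, the set $A=\{(\{\xi\},\xi):\xi<\kappa\}\cup(\{\emptyset\}\times I)$ is closed in $I^2$, and
\[y\in a\iff\exists z\,\bigl((z,y)\in A\wedge z\subseteq a\wedge\neg(z=\emptyset)\bigr).\]
Fix a homeomorphism $\pi:I^2\to I$.

\emph{Terms} are generated as follows. Each $a\in I$ is a term, and so is a symbol $\mathbf I$. If $t,t_1,\dots,t_n$ are terms, $a\in I$ and $e<\omega$, then $t[a]$ and $\{e\}(t_1,\dots,t_n)$ are terms. A term is thus one of countably many patterns, filled in with a finite tuple from $I$. We define predicates $\Node_t(y_1,\dots,y_m)$, for all $m$, and $\Eq_{s,t}$. The parameters of the terms count as arguments, so only countably many symbols are involved. Let
\begin{align*}
\Eq_{s,t}:\equiv{}&\forall y\,\bigl(\Node_s(y)\to\exists z\,(\Node_t(z)\wedge\Eq_{s[y],t[z]})\bigr)\\
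&\wedge\forall z\,\bigl(\Node_t(z)\to\exists y\,(\Node_s(y)\wedge\Eq_{s[y],t[z]})\bigr).
\end{align*}
On the empty sequence $\Node_t$ is $\top$. On nonempty sequences let
\[\Node_a(\bar y):\equiv y_m\in\dots\in y_1\in a,\quad\Node_{\mathbf I}(\bar y):\equiv y_m\in\dots\in y_1,\quad\Node_{t[a]}(\bar y):\equiv\Node_t(a,\bar y),\]
where the middle formula is $\top$ for $m=1$. For $t=\{e\}(\bar t\,)$, define $\Node_t(y,\bar y)$ according to the scheme coded by $e$, and let it be false if there is none:
\begin{enumerate}[label=(E\arabic*)]
\item $\Node_{t_i}(y,\bar y)$.
\item $\Node_{t_i}(y,\bar y)\wedge\neg\exists z\,(\Node_{t_j}(z)\wedge\Eq_{t_i[y],t_j[z]})$.
\item $(y=0\wedge\Node_{t_i}(\bar y))\vee(y=1\wedge\Node_{t_j}(\bar y))$.
\item $\exists z\exists z'\,\bigl(y=\pi(z,z')\wedge\Node_{t_1}(z)\wedge\Node_{\{c\}(t_1[z],t_2,\dots,t_n)}(z',\bar y)\bigr)$.
\item $\Node_{\{c\}(\{d_1\}(\bar t\,),\dots,\{d_m\}(\bar t\,))}(y,\bar y)$.
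\item $\mathsf S_{t,0}(y,\bar y)$, where for $j<\omega$, writing $\psi_j$ for $\exists z\,(z=j\wedge\Eq_{t_1,z})$,
\[\mathsf S_{t,j}(y,\bar y):\equiv\bigl(\psi_j\wedge\Node_{\{j\}(t_2,\dots,t_m)}(y,\bar y)\bigr)\vee\bigl(\neg\psi_j\wedge\mathsf S_{t,j+1}(y,\bar y)\bigr).\]
\end{enumerate}

Call $t$ \emph{good} if $\Node_t$ converges on all finite sequences, and those on which it is true form a well-founded tree. In that case $t[y]$ is good whenever $\Node_t(y)$ is true, and we define the \emph{value} of $t$ recursively as the set of values of these $t[y]$. The terms $a$ and $\mathbf I$ are good, with values $a$ and $I$. For good $s$ and $t$, induction on the trees shows that $\Eq_{s,t}$ converges, and is true exactly when their values agree.

Suppose that $\{e\}(\bar x)$ converges to $x$. Then for all good terms $\bar t$ with values $\bar x$, the term $\{e\}(\bar t\,)$ is good with value $x$. This follows by induction on the computation. In each of the six clauses, every term consulted is good by assumption or by the induction hypothesis, and the clause describes a well-founded tree with the required value. In (E6) the search stops at $j=x_1$.

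So the values of good terms form a transitive set that contains $I$ and is closed under the $E$-recursive functions. In particular every $\alpha<\theta_\kappa$ is such a value. Finally, add the predicates $\mathsf W_t:\equiv\forall y\,(\Node_t(y)\to\mathsf W_{t[y]})$. For good $t$, induction on the tree shows that $\mathsf W_t$ is true, with height at least the rank of the value of $t$.
\end{proof}

We now run a program inside a rule. Each call receives a few vertices that become active when it is started, and infinitely many that become active if it turns out to be true. The latter implement negation, by Lemma \ref{L:basic}(4).

\begin{proposition}\label{P:simulation}
For every program there is a closed rule on a vertex space $T=\bigsqcup_{n<\omega}T_n$ such that for each true call $p$ there is $t\in T$ with $|p|\leq\rho(K_t)<\infty$.
\end{proposition}
\begin{proof}
We unfold the calls into \emph{nodes}. Each call $p$ is a node, called a root, with associated call $p$. If $x$ is a node with associated call $q$, put $Y(x)=Y(q)$. For $y\in Y(x)$ and $\epsilon\in\{0,1\}$, the sequence $xy\epsilon$ is then a node with associated call $q_{y,\epsilon}$. Convergence, truth and height of a node refer to its associated call. The \emph{shape} of the node $\mathsf P(\bar a)y_1\epsilon_1\cdots y_n\epsilon_n$ is $(\mathsf P,\epsilon_1,\dots,\epsilon_n)$. There are countably many shapes, and the nodes of a given shape form a closed subset of a finite power of $I$.

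The vertices are the pairs $(x,j)$ with $x$ a node and $j<\omega$. A level is specified by $j$ and the shape of $x$. Let
\[U_x=\{(x,0),(x,1)\},\qquad U'_x=\{(x,2),(x,3)\},\qquad W_x=\{(x,j):j\geq4\}.\]
The elements of $U_x\cup U'_x$ are the \emph{start vertices} of $x$. Let $(C_x)$ be the least family of complexes satisfying the first equation below, and define $J_x$ by the second:
\[C_x=\langle U_x\cup U'_x\rangle*\Bigl(\{\emptyset\}\cup\bigcup_{y\in Y(x)}C_{xy0}*C_{xy1}\Bigr),\qquad J_x=\{\emptyset\}\cup\bigcup_{y\in Y(x)}\langle W_{xy1}\rangle.\]
Next we define complexes $S_x$ and $P_x$ by recursion on the length of $x$, using the abbreviations
\[Q_x=P_x*C_x,\qquad O_x=Q_x*J_x.\]
For a root, $S_x=\emptyset$ and $P_x=\{\emptyset\}$. Further,
\[S_{xy0}=S_x,\qquad P_{xy0}=P_x,\qquad S_{xy1}=O_{xy0},\qquad P_{xy1}=O_{xy0}*\langle U_x\rangle.\]
Thus $P_x$ is the join of the complexes $C_{zy0}*J_{zy0}*\langle U_z\rangle$ over all initial segments $zy1$ of $x$. It uses no shape equal to or extending that of $x$, so all these joins are between disjoint sets of levels. The rule is
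\[K_t=S_x\ \text{ for }t\in U_x\cup U'_x,\qquad K_t=O_x\ \text{ for }t\in W_x.\]

To see that it is closed, fix the shape of $x$ and the levels of a configuration $F$. Then $F\in C_x$ says that $F$ consists of start vertices of nodes extending $x$, that those nodes properly extending $x$ all have the same next entry $y$, and that the corresponding parts of $F$ lie in $C_{xy0}$ and $C_{xy1}$. Here $y$, when it occurs, is a coordinate of $F$. So the condition is closed in $(x,F)$, by induction on how much longer than $x$ the nodes in $F$ are. The condition $F\in J_x$ is closed as well. In a join, the division of $F$ among the factors is determined by its levels. Hence membership of $F$ in $S_x$, $P_x$, $Q_x$ or $O_x$ is closed in $(x,F)$.

Call $x$ \emph{idle} if $\rho(S_x)=\infty$. If $x'$ equals or extends $x$ then $S_x\subseteq S_{x'}\subseteq P_{x'}\subseteq O_{x'}$. So if $x$ is idle, no vertex of such an $x'$ is ever active.

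Call $x$ \emph{ready} if $P_x$ has no clique and is alive at some stage at which the start vertices of $x$ are active. Roots are ready. By Lemma \ref{L:basic}(4), we have:
\begin{itemize}
\item[$(\dagger)$] If $x$ is ready, $K\supseteq P_x$ does not use the levels of $U_x\cup U'_x$, and $\rho(K)<\infty$, then both $K*\langle U_x\rangle$ and $K*\langle U'_x\rangle$ are alive at $\rho(K)+2$. For the second of these, $K$ may use the levels of $U_x$.
\end{itemize}

\begin{claim}
Let $x$ be ready and convergent.
\begin{enumerate}
\item $C_x$ has no clique, and $|x|\leq\rho(Q_x)<\infty$.
\item If $x$ is true, then no vertex of $J_x$ is ever active, and $\rho(O_x)=\rho(Q_x)$.
\item If $x$ is false, then $\rho(O_x)=\infty$.
\end{enumerate}
\end{claim}
\begin{claimproof}
We argue by induction on $|x|$. Fix $y\in Y(x)$, and write $x_0=xy0$ and $x_1=xy1$. The node $x_0$ is ready, so the claim applies to it. Since $Q_{x_0}*\langle U'_x\rangle\subseteq Q_x$, $(\dagger)$ gives
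\begin{equation}\label{E:guard}
\rho(Q_x)\geq\rho(Q_{x_0})+2.
\end{equation}
If $x_0$ is false then $\rho(S_{x_1})=\rho(O_{x_0})=\infty$, so $x_1$ is idle.

Suppose that $x_0$ is true. Then $\beta=\rho(O_{x_0})<\infty$, and the start vertices of $x_1$ are active at $\beta+2$. By $(\dagger)$, $P_{x_1}$ is alive at $\beta+2$. No factor of $P_{x_1}=P_x*C_{x_0}*J_{x_0}*\langle U_x\rangle$ has a clique, so neither does $P_{x_1}$. Thus $x_1$ is ready, and the claim applies to it too. Let
\[K=P_x*\langle U_x\rangle*C_{x_0}*C_{x_1}.\]
Then $Q_{x_1}=K*J_{x_0}$, and no vertex of $J_{x_0}$ is ever active, so $\rho(K)=\rho(Q_{x_1})$ by Lemma \ref{L:basic}(3). Since $K*\langle U'_x\rangle\subseteq Q_x$, $(\dagger)$ gives
\begin{equation}\label{E:body}
\rho(Q_x)\geq\rho(Q_{x_1})+2.
\end{equation}

(1) Any two vertices of a clique of $C_x$ lie in a common face. So, apart from start vertices of $x$, they all belong to nodes extending $xy0$ or $xy1$ for a single $y$. This would give a clique of $C_{xy0}$ or of $C_{xy1}$. But each of these two nodes is idle or satisfies the claim. Hence $C_x$ has no clique, nor does $Q_x$, and $\rho(Q_x)<\infty$ by Lemma \ref{L:basic}(5). The lower bound follows from \eqref{E:guard} and \eqref{E:body}.

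(2) If $x$ is true, then each $xy1$ is idle, or is false and satisfies the claim. Either way $\rho(O_{xy1})=\infty$, so no vertex of $W_{xy1}$ is ever active. Now apply Lemma \ref{L:basic}(3).

(3) Choose $y$ with $x_0$ and $x_1$ both true. The vertices of $W_{x_1}$ are active at $\rho(O_{x_1})+2=\rho(Q_{x_1})+2$. By \eqref{E:body}, $Q_x$ is alive at that stage. As $O_x\supseteq Q_x*\langle W_{x_1}\rangle$, Lemma \ref{L:basic}(4) gives $\rho(O_x)=\infty$.
\end{claimproof}

For a true call $p$, apply the claim to the root $p$ and take any $t\in W_p$.
\end{proof}

Combining Lemma \ref{L:program} with Propositions \ref{P:simulation}, \ref{P:closed to open} and \ref{P:realization}, we obtain a realizable rule whose tower satisfies
\begin{equation}\label{E:long}
M_{\alpha+1}\neq M_\alpha\quad\text{for all }\alpha<\theta_\kappa.
\end{equation}
Fix this rule. We can halt its tower at a prescribed successor stage, by arranging for an automorphism without fixed points to enter at that stage.

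\begin{proposition}\label{P:successor}
For every $\alpha<\theta_\kappa$, some closed subgroup of a $\kappa$-automorphism group has a normalizer tower of length $\alpha+1$.
\end{proposition}
\begin{proof}
Choose $m^*\in M_{\alpha+1}\setminus M_\alpha$ and let $K=K_{\supp m^*}$. This is an open complex with $\rho(K)=\alpha$. Let $N$ be a second copy of the $R$-module $R$, and put
\[N_\beta=\{r\in N:K/\supp r\text{ is dead at }\beta\}.\]
Then $N_0=\{r:\supp r\cap K=\emptyset\}$ is a closed submodule, and $N_{\alpha+1}=N$. Also $r_\emptyset=0$ for all $r\in N_\alpha$, since $r_\emptyset\neq0$ implies $K/\supp r=K$. Form $\Gamma'=(R\oplus M\oplus N)\rtimes B$ as in Lemma \ref{L:one step}, using the module $M\oplus N$ and the homomorphism $(c,0)$. The computation in Proposition \ref{P:realization} shows that $\Gamma'_\beta=(R\oplus M_\beta\oplus N_\beta)\rtimes B_\beta$ is the normalizer tower of $\Gamma'_0$ in $\Gamma'$.

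Let $S=\exp(k)\leq k^\times$, a discrete group. Let $s\in S$ multiply the $\sigma$-components of $R$ and $N$ by $s^{|\sigma|}$, the $(\ell,\sigma)$-component of $M$ by $s^{|\sigma|+1}$, and $B$ by $s$. This respects the ring and module structures and commutes with $u$ and $c$. So $S$ acts continuously by automorphisms on $\Gamma$ and on $\Gamma'$. It preserves supports, and hence each $\Gamma_\beta$ and $\Gamma'_\beta$. Thus the normalizer of $\Gamma'_\beta$ in $\Gamma'\rtimes S$ is $\Gamma'_{\beta+1}\rtimes S$.

Let $\chi:\Gamma'\to k$ send an element to the $\emptyset$-component of its $N$-coordinate. This is a continuous $S$-invariant homomorphism, so
\[\Omega=\{(g,s)\in\Gamma'\rtimes S:s=\exp\chi(g)\}\]
is a closed subgroup of $\Gamma'\rtimes S$. It contains $\Gamma'_\alpha$, on which $\chi$ vanishes. Therefore the normalizer tower of $\Gamma'_0$ in $\Omega$ has terms $\Omega_\beta=\Gamma'_\beta$ for $\beta\leq\alpha$, and $\Omega_{\alpha+1}=\Omega\cap(\Gamma'_{\alpha+1}\rtimes S)$. These terms are strictly increasing, by \eqref{E:long}.

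It remains to show that $\Omega_{\alpha+1}$ is self-normalizing in $\Omega$. Forgetting the $N$-coordinate is a homomorphism of $\Omega$ onto $\Gamma\rtimes S$. Since $N_{\alpha+1}=N$, the group $\Omega_{\alpha+1}$ is the preimage of $\Gamma_{\alpha+1}\rtimes S$. So it suffices to show that any $g\in\Gamma$ normalizing $\Gamma_{\alpha+1}\rtimes S$ lies in $\Gamma_{\alpha+1}$.

Fix $s\in S\setminus\{1\}$. Then $g\,s(g)^{-1}\in\Gamma_{\alpha+1}$. If $b$ is the $B$-coordinate of $g$, this gives $(1-s)b\in B_{\alpha+1}$, so $b\in B_{\alpha+1}$. After multiplying $g$ by an element of $\Gamma_{\alpha+1}$ we may thus assume that $g=m\in M$, and then $m-s(m)\in M_{\alpha+1}$. As $s$ is not a root of unity, $m-s(m)$ has the same support as $m$. By Proposition \ref{P:realization}, $m\in M_{\alpha+1}$.
\end{proof}

\begin{theorem}\label{T:main}
Every centerless group $G$ of cardinality $\kappa$ satisfies $\tau(G)\leq\theta_\kappa$. If $\gamma=\theta_\kappa$, or if $\gamma<\theta_\kappa$ is a successor ordinal, then $\tau(G)=\gamma$ for some centerless group $G$ of cardinality $\kappa$. In particular, $\tau_\kappa=\theta_\kappa+1$.
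\end{theorem}
\begin{proof}
The first assertion is Proposition \ref{P:upper}. By \eqref{E:long} and Lemma \ref{L:closed start}, some centerless $G$ of cardinality $\kappa$ has $\tau(G)\geq\theta_\kappa$, and hence $\tau(G)=\theta_\kappa$. Proposition \ref{P:successor} and Lemma \ref{L:closed start} give every length $1+\alpha+1$ with $\alpha<\theta_\kappa$. This covers all successor ordinals below $\theta_\kappa$ except $1$, for which we apply Fact \ref{F:JST} to the trivial subgroup of $\mathbb Z/2\mathbb Z$.
\end{proof}

\end{document}
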